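\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}
\newcommand{\CG}{\mathcal G}
\newcommand{\CW}{\mathcal W}
\newcommand{\CL}{\mathcal L}
\newcommand{\TM}{\mathsf M}
\newcommand{\St}{\mathrm{St}}
\newcommand{\El}{\mathrm E}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb Z}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cort}[thm]{Corollary}
\newtheorem{lemt}[thm]{Lemma}
\newtheorem{prpt}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfnt}[thm]{Definition}
\numberwithin{equation}{section}

\title[Steinberg presentations and embeddings]{Steinberg presentations and the embedding problems of Higman and Boone--Higman}
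\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a finitely generated Lie algebra over a finitely generated field. We prove that $L$ embeds in a finitely presented Lie algebra if and only if it is recursively presented, and in a finitely presented central simple Lie algebra if and only if linear dependence in $L$ is decidable. The second statement is also proved for associative algebras. The same construction proves the Boone--Higman conjecture: every finitely generated group with solvable word problem embeds in a finitely presented simple group.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finitely generated group. Higman proved that $G$ embeds in a finitely presented group exactly when it is recursively presented (\cite{H}). Boone and Higman proved that $G$ has solvable word problem exactly when it embeds in a simple subgroup of a finitely presented group (\cite{BH}). The {\it Boone--Higman conjecture} asserts that the simple group itself can be taken finitely presented. It has been verified for many classes, among them hyperbolic groups (\cite{BBMZ2}) and automorphism groups of free groups (\cite{BFHZ}); see \cite{BBMZ1} for a survey.

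Both problems make sense for algebras. For associative algebras, Higman's theorem is due to Belyaev (\cite{Bel}), and results of Boone--Higman type for rings, without finite presentability of the simple ring, appear in \cite{EMN}. Whether Higman's theorem holds for Lie algebras is an old question of Bokut. A positive answer was put forward in \cite{Ku}, but later authors have continued to treat the question as open (see \cite{KS,Ch}).

In this paper we prove Higman's theorem for Lie algebras (Theorem \ref{main1}), and the Boone--Higman conjecture for Lie algebras and associative algebras (Theorem \ref{main2}) and for groups (Theorem \ref{main3}). We know of no earlier proof of the last two theorems, although our account of the work on these embedding problems does not go beyond 2025.

Our starting point is the method by which Chen, Jing, Kong and Tan obtain presentations of twisted toroidal Lie algebras (\cite{CJKT}, following \cite{MRY}). They compare the presented algebra with its intended model on the non-isotropic root spaces and deduce that the kernel is central, so that only a universal central extension remains to be computed. We apply this to $\gl_5(R)$, where $R$ is a finitely presented associative algebra. The embedding problems then become the problem of enlarging the coefficient algebra so that it is finitely presented, or finitely presented and simple, while the central extension disappears. For groups we do the same with Steinberg groups, and finish with the twisted Brin--Thompson groups of \cite{BZ,Za}.

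The finite presentability of Steinberg groups and Lie algebras is known (\cite{KM,ZZ}; see also \cite{MZZ}), as is the central extension in the Lie case (\cite{KL}). The main new ingredient is the coefficient algebra (Theorem \ref{main0}). Its construction draws on three existing ideas: Higman embeddings that control word length (\cite{Ol,BO}), self-simulation by the recursion theorem as used for tilings (\cite{DRS}), and ascending HNN extensions as a source of finite presentations (\cite{G}).

Section 2 fixes our conventions on presentations. In Section 3 we present $\gl_5(R)$ and state the main theorems. The coefficient algebra is built in Section 4. Section 5 treats Lie and associative algebras, and Section 6 treats groups.

Throughout, $k$ is a field finitely generated over its prime field, of any characteristic. Associative algebras are unital, and tensor products are over $k$. We write $Y^*$ for the set of words in an alphabet $Y$, and $|w|$ for the length of a word.

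\section{Presentations of algebras}

\subsection{The word problem}
The field $k$ is computable. A finitely generated Lie or associative algebra is {\it recursively presented} if it has a recursively enumerable set of defining relations. We say that it has {\it solvable word problem} if an algorithm decides whether finitely many given elements are linearly dependent. For finite $k$ this is the same as deciding equality. An algebra is {\it central simple} if it is simple and only the scalars commute with all its multiplication operators.

The following lemma gives the easy halves of our theorems. Part (b) is a form of Kuznetsov's argument, and explains our definition of the word problem.

\begin{lemt}\label{easy}
Let $L$ be a finitely generated subalgebra of a finitely presented Lie or associative algebra $P$.

(a) $L$ is recursively presented.

(b) If $P$ is central simple, then $L$ has solvable word problem.
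\end{lemt}
\begin{proof}
The equalities true in $P$ can be enumerated. This gives (a), and shows that the linearly dependent tuples can be enumerated. For (b), fix $0\ne x_0\in P$. By the density theorem, $x_1,\dots,x_n$ are independent if and only if the multiplication algebra of $P$ contains operators $D_i$ with $D_ix_j=\delta_{ij}x_0$. So the independent tuples can be enumerated too.
\end{proof}

\subsection{Rules and ambiguities}\label{rules}
Let $Y$ be a finite totally ordered alphabet, and denote its least letter by $z$. We order $Y^*$ first by the number of letters different from $z$, then by length, and then lexicographically from the left. This is a well-order compatible with multiplication. The largest word occurring in $0\neq f\in k\la Y\ra$ is its {\it leading word} $\bar f$. A {\it rule} is a monic polynomial with non-empty leading word.

Let $\CR$ be a set of rules. A word is {\it irreducible} if it has no subword $\bar f$ with $f\in\CR$. An {\it ambiguity} of $f,g\in \CR$ is a word $w=u\bar fv=u'\bar gv'$ in which the two displayed occurrences share a letter and together cover $w$. We exclude the case of one rule in one position. The {\it composition} of the ambiguity is $ufv-u'gv'$. The ambiguity is {\it resolvable} if its composition is a linear combination of elements $u''hv''$ with $h\in\CR$ and $u''\bar hv''<w$.

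\begin{lemt}[Diamond lemma, \cite{Ber}]\label{diamond}
If all ambiguities of $\CR$ are resolvable, then the irreducible words form a basis of $k\la Y\ra/(\CR)$.
\end{lemt}

\section{The Lie algebra $\gl_5(R)$ and the embedding theorems}

\subsection{The Steinberg presentation}
In this subsection $R=k\la Y\ra/(f_1,\dots,f_s)$ is a finitely presented associative algebra.

\begin{dfnt}
Let $\CM(R)$ be the Lie algebra with generators $e_{ij}(w)$, where $1\le i\ne j\le5$ and $w\in Y^*$, and with relations
\begin{align*}
&\text{(S1)}\quad [e_{ij}(u),e_{jl}(v)]=e_{il}(uv) &&\text{if } i\ne l,\\
&\text{(S2)}\quad [e_{ij}(u),e_{pq}(v)]=0 &&\text{if } j\ne p,\ i\ne q,\\
&\text{(S3)}\quad e_{ij}(f_1)=\dots=e_{ij}(f_s)=0.
\end{align*}
Here $e_{ij}$ is extended linearly to $k\la Y\ra$.
\end{dfnt}

By (S1) and (S3), each $e_{ij}$ factors through $R$. Thus $\CM(R)$ is the Steinberg Lie algebra $\mathfrak{st}_5(R)$. The next lemma is known (\cite{ZZ}); we include a proof valid in every characteristic.

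\begin{lemt}\label{stfp}
The Lie algebra $\CM(R)$ is finitely presented.
\end{lemt}
\begin{proof}
Let $\CM_n$ be defined by the generators with $|w|\le n$ and the relations (S1), (S2) with $|uv|\le n$. It suffices to show that $\CM_n\to\CM_{n+1}$ is an isomorphism for $n\ge2$. We work in $\CM_n$.

Let $w=uvv'$ have length $n+1$, with $u,v,v'$ non-empty, and let $i,j,p,l$ be distinct. The Jacobi identity gives
\[
[e_{ij}(u),e_{jl}(vv')]=[e_{ij}(u),[e_{jp}(v),e_{pl}(v')]]=[e_{ip}(uv),e_{pl}(v')].
\]
So this bracket is unchanged when both the cut of $w$ and the middle index are changed. There are at least two cuts and three middle indices, so it depends on neither. We call it $e_{il}(w)$.

Now let $|uv|=n+1$. Relation (S1) holds by definition if $u$ and $v$ are non-empty. If $u$ is empty, write $e_{jl}(v)=[e_{jp}(v'),e_{pl}(v'')]$ with $v',v''$ non-empty and $p\notin\{i,j,l\}$, and apply $\ad e_{ij}(1)$. The case of empty $v$ is symmetric. For (S2) we may assume $|v|\ge2$. Write $e_{pq}(v)=[e_{pl}(v'),e_{lq}(v'')]$ with $v',v''$ non-empty and $l\notin\{i,j,p,q\}$. Both factors commute with $e_{ij}(u)$ in $\CM_n$. We have thus constructed the inverse map $\CM_{n+1}\to\CM_n$.
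\end{proof}

We write $\HH_n$ for Hochschild homology over $k$, so that $\HH_0(R)=R/[R,R]$.

\begin{prpt}\label{glfp}
Assume that $\HH_0(R)=\HH_1(R)=0$.

(a) The Lie algebra $\gl_5(R)$ is finitely presented.

(b) If $R$ is central simple, then $\gl_5(R)/k$ is finitely presented and central simple.
\end{prpt}
\begin{proof}
(a) Define $\pi:\CM(R)\to\gl_5(R)$ by $e_{ij}(x)\mapsto xE_{ij}$. Its image $\mathfrak{sl}_5(R)$ consists of the matrices with trace in $[R,R]$, so $\pi$ is onto. Both algebras are graded by the root lattice of type $A_4$.

We have $[e_{pq}(R),[e_{ij}(R),e_{ji}(R)]]\subset e_{pq}(R)$. For $\{p,q\}\ne\{i,j\}$ this follows from the Jacobi identity, and otherwise we first write $e_{pq}(x)$ as a bracket through a third index. Hence the components of $\CM(R)$ of non-zero degree are the spaces $e_{ij}(R)$, and $\pi$ is injective on them. So $\ker\pi$ lies in degree zero. Its bracket with a generator lies in $\ker \pi$ and has non-zero degree, so $\ker\pi$ is central.

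By the theorem of Kassel and Loday (\cite{KL}), $\pi$ is the universal central extension of $\mathfrak{sl}_5(R)$, and its kernel is the cyclic homology group $\mathrm{HC}_1(R)$. This group is a quotient of $\HH_1(R)=0$. Now apply Lemma \ref{stfp}.

(b) The quotient is finitely presented by (a). For a matrix $x=(x_{ij})$ we have
\begin{equation}\label{entry}
[E_{11},[E_{13},[E_{42},x]]]=-x_{34}E_{12}.
\end{equation}
Moreover, $\ad(yE_{11})$ and $-\ad(yE_{22})$ act on $RE_{12}$ as left and right multiplication by $y$.

Let $I$ be an ideal of $\gl_5(R)$ not contained in $k$. A diagonal matrix commuting with all $yE_{ij}$ $(i\ne j)$ lies in $k$, so some element of $I$ has a non-zero entry off the diagonal. After permuting indices, \eqref{entry} and the simplicity of $R$ give $RE_{12}\subset I$. Then $I$ contains every $RE_{ij}$ with $i\ne j$, and $I=\gl_5(R)$.

A linear map of $\gl_5(R)/k$ commuting with the adjoint action preserves $RE_{12}$ by \eqref{entry}. It acts there as an $R$-bimodule map, hence as a scalar. By simplicity it equals this scalar everywhere.
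\end{proof}

\subsection{The embedding theorems}
The coefficient algebras are supplied by the following result, which is proved in Section 4.

\begin{thm}\label{main0}
Let $A\ne0$ be a finitely generated associative algebra with solvable word problem. There are a finitely presented associative algebra $B\supset A$ and an injective, non-surjective endomorphism $\phi$ of $B$ with the following properties.
\begin{enumerate}
\item[(a)] There are a basis $\mathcal B\ni 1$ of $B$ and elements $b,a_u\in B$ $(u\in\mathcal B)$ such that $a_u\phi(v)b=\delta_{uv}$ for all $u,v\in\mathcal B$.
\item[(b)] There is $z\in B$ with $\phi(z)=z$ and $\phi(B)\subset[B,z]$.
\item[(c)] $A$ commutes with $\phi(B)$.
\end{enumerate}
\end{thm}

Our main results are the next three theorems. The first two are proved in Section 5 and the third in Section 6.

\begin{thm}\label{main1}
A finitely generated Lie algebra over $k$ embeds in a finitely presented Lie algebra if and only if it is recursively presented.
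\end{thm}

\begin{thm}\label{main2}
A finitely generated Lie (resp.\ non-zero associative) algebra over $k$ embeds in a finitely presented central simple Lie (resp.\ associative) algebra if and only if it has solvable word problem.
\end{thm}

\begin{thm}\label{main3}
A finitely generated group embeds in a finitely presented simple group if and only if it has solvable word problem.
\end{thm}

\section{Proof of Theorem \ref{main0}}

\subsection{Relations imposed by a Turing machine}\label{machine}
In this subsection we derive any recursively enumerable set of relations from finitely many, using rules that never lengthen a word.

Let $X$ be a finite ordered alphabet with least letter $z$. Fix a finite set $C\subset k$ that contains $-1$ and generates the field $k$. Let $\Sigma$ consist of new symbols $\hat x$ $(x\in X\cup C)$ and $\oplus$. A word $u\in\Sigma^*$ defines a polynomial $f_u\in k\la X\ra$: drop the hats, read $\oplus$ as addition, and read an empty product as $1$. Every polynomial has a multiple $f_u$ by a non-zero scalar.

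Let $\TM$ be a deterministic Turing machine with input alphabet $\Sigma$, blank $\square$, and one tape, infinite to the right. Set
\[
\CW(\TM)=\{f_u\mid \TM\text{ accepts }u\}.
\]
Let $Z$ consist of $\Sigma\cup\{\square\}$ together with all triples $(\sigma,\gamma,s)$, where $\sigma\in\Sigma\cup\{\square\}$, $\gamma$ is a tape symbol, and $s$ is a state or a dash. A {\it configuration} is a word of triples, exactly one of which carries a state. Its first components form its {\it record}. Define a length-preserving partial map $\tau$ on $Z^*$ as follows.
\begin{itemize}
\item A word $u\square^m$ with $u\in\Sigma^*$ and $m\ge1$ goes to the initial configuration whose record and tape are both $u\square^m$.
\item A configuration in an accepting state goes to its record.
\item Any other configuration goes to its successor, with the same record, provided $\TM$ has a move that stays inside the word.
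\end{itemize}
Elsewhere $\tau$ is undefined, and we then write $\tau(w)=0$.

The graph of $\tau$ is a regular language over $Z\times Z$. From $\TM$ we construct a complete deterministic finite automaton recognizing it, with state set $\Theta$, initial state $\theta_0$ and transitions $\theta\mapsto\theta^{(\zeta,\zeta')}$. Introduce the alphabets
\[
H=\Theta\sqcup\{\eta,\xi_1,\xi_2,\xi_3\},\qquad Y=X\sqcup Z\sqcup\{\alpha,\omega\}\sqcup H,
\]
and order $Y$ so that $X$ comes first and $H$ last.

For each $h\in H$ and $\zeta\in Z\cup\{\omega\}$ we take one rule with leading word $h\zeta$. Written as equations, the rules for $\eta$ and for $\theta\in\Theta$ are
\begin{gather*}
\eta\zeta=\zeta\eta,\qquad \theta\zeta=\sum_{\zeta'\in Z}\zeta'\,\theta^{(\zeta,\zeta')}\qquad(\zeta\in Z),\\
\eta\omega=\omega,\qquad \theta\omega=\omega\ \text{ if $\theta$ is accepting},\qquad \theta\omega=0\ \text{ otherwise}.
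\end{gather*}
The products $\xi_i\zeta$ are given by the table
\[
\begin{array}{c|ccccc}
 &\hat x&\oplus&\square&\text{a triple}&\omega\\ \hline
\xi_1&\xi_1&\xi_1+\xi_2&\xi_1&0&0\\
\xi_2&x\xi_2&\xi_3&\xi_2&0&1\\
\xi_3&\xi_3&\xi_3&\xi_3&0&1
\end{array}
\]
This finite set $\CG_0$ of rules has no ambiguities. Let $\red$ denote reduction to normal form with respect to it.

Let $V_n$ be the span of the words of length $n$ in $Z$, and $V_n'=V_n\omega$. For $v$ in one of these spaces, set
\[
\lambda(v)=\alpha\red((\eta-\theta_0)v),\qquad \mu(v)=\red((\xi_1+\xi_2)v).
\]
The words in $\lambda(v)$ have the form $\alpha wh$, with $w\in Z^*$ of length $n$. Here $h\in\Theta\cup\{\eta\}$ if $v\in V_n$, and $h=\omega$ if $v\in V_n'$. The words in $\mu(v)$ have length at most $n+1$.

\begin{lemt}\label{kernel}
The map $\lambda$ is injective on $V_n$. The space $\mu(V_n'\cap\ker\lambda)$ is spanned by the $f_u$ such that $|u|<n$ and $\TM$ accepts $u$ within $n$ cells.
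\end{lemt}
\begin{proof}
For $v\in V_n$, the terms of $\lambda(v)$ ending in $\eta$ add up to $\alpha v\eta$. This gives the first claim.

For $w\in Z^*$ we have $\lambda(w\omega)=\alpha(w-\tau(w))\omega$. A vector of $V_n$ fixed by $\tau$ is supported on the periodic words and is constant on each periodic orbit. So $V_n'\cap\ker\lambda$ is spanned by the sums $\sum_{w\in O}w\omega$ over the periodic orbits $O$ of words of length $n$.

By the table, $\mu(w\omega)=0$ if $w$ is a configuration, and $\mu(u\square^m\omega)=f_u$. Since $\tau$ preserves the record, a periodic orbit contains at most one word $u\square^m$. Such a word is periodic exactly when $\TM$ accepts $u$ within $|u|+m$ cells.
\end{proof}

In each space $V_n$ and $V_n'$, choose by Gaussian elimination vectors $v$ whose images $\lambda(v)$ are monic, have distinct leading words, and form a basis of the image of that space. Let $\CG_1$ be the set of the resulting rules $\lambda(v)-\mu(v)$, and put $\CG(\TM)=\CG_0\cup\CG_1$.

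\begin{prpt}\label{higman}
(a) The leading words of $\CG(\TM)$ contain no letter of $X$. The rules with leading word of a given length $n$ form a finite list, computable from $\TM$ and $n$.

(b) The ideal $(\CG(\TM))$ is finitely generated and contains $\CW(\TM)$.

(c) Let $\CR\supset\CG(\TM)$ be a set of rules such that every element of $\CW(\TM)$ is a scalar multiple of an element of $\CR$. Then the ambiguities of $\CG(\TM)$ are resolvable in $\CR$.
\end{prpt}
\begin{proof}
Part (a) is clear from the construction. For (b), put
\[
f=\lambda(1)-\mu(1)=\alpha(\eta-\theta_0)-\xi_1-\xi_2.
\]
Then $fv\equiv\lambda(v)-\mu(v)$ modulo $(\CG_0)$. So the ideal is generated by $\CG_0$ and $f$, and it contains $\CW(\TM)$ by Lemma \ref{kernel}.

For (c), the only ambiguities are the words $w=\bar g\zeta$, where $g=\lambda(v)-\mu(v)\in\CG_1$ with $v\in V_n$, and $\zeta\in Z\cup\{\omega\}$. Every word of $g$ ends in a letter of $H$. Applying one rule of $\CG_0$ at the end of each word of $g\zeta$ gives $\lambda(v\zeta)-\mu(v\zeta)$. Thus the composition equals $\lambda(v\zeta)-\mu(v\zeta)$ up to multiples of rules with leading words below $w$, and all words of $\lambda(v\zeta)$ are below $w$.

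Write $v\zeta=v_0+\sum c_iv_i$, where $\lambda(v_0)=0$, the $v_i$ are among the chosen vectors, and $c_i\neq0$. Then
\[
\lambda(v\zeta)-\mu(v\zeta)=\sum c_i\big(\lambda(v_i)-\mu(v_i)\big)-\mu(v_0).
\]
The leading words of the $\lambda(v_i)$ are distinct, so the largest occurs in $\lambda(v\zeta)$, and all are below $w$. By Lemma \ref{kernel}, $\mu(v_0)$ is a combination of elements of $\CW(\TM)$ of degree less than $n$. Their words are also below $w$.
\end{proof}

As a by-product we recover Belyaev's theorem (\cite{Bel}).

\begin{cort}\label{belyaev}
A recursively presented algebra $k\la X\ra/I\ne0$ embeds in a finitely presented associative algebra.
\end{cort}
\begin{proof}
Let $\TM$ accept the words $u$ with $f_u\in I$, and let $\CR$ consist of $\CG(\TM)$ and all monic elements of $I$. A composition of two elements of $I$ lies in $I$. So Proposition \ref{higman} shows that all ambiguities are resolvable and that $(\CR)$ is finitely generated. Apply Lemma \ref{diamond}.
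\end{proof}

\subsection{A self-similar set of rules}
Let $g_1,\dots,g_\ell$ generate $A$. From now on we take
\[
X=\{z<p<q<r<a<b<c<d<g_1<\dots<g_\ell\},\qquad K=\{z,p,q,r\}.
\]
List $K^*$ effectively as $w_0,w_1,\dots$ in order of length, so that $|w_j|\le j$.

Let $\TM$ be any machine as in Section \ref{machine}, and write its alphabet as $Y=\{z<y_1<\dots<y_m\}$. Define an endomorphism $\phi$ of $k\la Y\ra$ by
\[
\phi(z)=z,\qquad \phi(y_i)=p\,q^{m-i}r^i.
\]
It is strictly increasing on words for the order of Section \ref{rules}, so $\overline{\phi(f)}=\phi(\bar f)$. We call the words $\phi(y)$, $y\in Y$, {\it blocks}. The letters $z$ and $p$ occur only at the start of a block and determine its length. Hence two words in $\phi(Y^*)$ can overlap only in whole blocks.

Let $\CR(\TM)$ consist of the following rules.
\begin{enumerate}
\item[(R1)] The rules of $\CG(\TM)$.
\item[(R2)] $v-\mathrm{nf}(v)$, for each word $v$ in the $g_i$ that is, in $A$, a combination of smaller words. The remaining words in the $g_i$ form a basis of $A$, and $\mathrm{nf}(v)$ is the expansion of $v$ in this basis.
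\item[(R3)] $g_i\kappa-\kappa g_i$, for $1\le i\le\ell$ and $\kappa\in K$.
\item[(R4)] $dc^jz-zdc^j-w_j$, for $j\ge0$.
\item[(R5)] $ac^j\phi(v)b-\delta_{w_j,\phi(v)}$, for $j\ge0$ and each $\CR(\TM)$-irreducible $v\in Y^*$.
\item[(R6)] $\phi(f)$, for $f\in\CR(\TM)$.
\end{enumerate}
In (R2)--(R5) the leading word is written first.

This is a definition by induction on the length of the leading word. In (R5), the irreducibility of $v$ depends only on rules with leading word of length at most $|v|$. Inductively no leading word begins with $z$, so $|\phi(\bar f)|>|\bar f|$ in (R6). By Proposition \ref{higman}(a) and the solvability of the word problem in $A$, the rules with leading word of length $n$ form a finite list, computable from $\TM$ and $n$. No assumption on the behaviour of $\TM$ is needed for this.

Let $\mathcal H(\TM)\subset k\la X\ra$ be the set of rules (R2)--(R6). The alphabet $\Sigma$ does not depend on $\TM$, and the set of pairs $(\TM,u)$ such that $f_u$ is a non-zero scalar multiple of an element of $\mathcal H(\TM)$ is recursively enumerable. By Kleene's recursion theorem, some machine $\TM$ accepts exactly those $u$ for which $(\TM,u)$ lies in this set. We fix such a machine and write $\CR=\CR(\TM)$. Thus
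\begin{equation}\label{fixed}
\text{$\CW(\TM)$ and $\mathcal H(\TM)$ have the same elements up to non-zero scalars.}
\end{equation}

\begin{lemt}\label{confluent}
All ambiguities of $\CR$ are resolvable.
\end{lemt}
\begin{proof}
We use induction on the length of the ambiguity $w$. By Proposition \ref{higman}(a), a rule (R1) can meet only another rule (R1). These ambiguities are resolvable by Proposition \ref{higman}(c) and \eqref{fixed}.

The leading words of (R2), \dots, (R6) begin with $g_i,g_i,d,a,p$ respectively. The letter $d$ occurs only at the start of the words $dc^jz$, and no leading word begins with $c$ or $z$. So (R4) takes part in no ambiguity.

The letters $a$ and $b$ occur only at the two ends of the words $ac^j\phi(v)b$. In an ambiguity involving (R5), the other leading word must therefore lie inside $c^j\phi(v)$. It then has the form $\phi(\bar f)$ with $f\in\CR$, and $\bar f$ is a subword of $v$. This contradicts the irreducibility of $v$.

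Three cases remain.

(i) {\it Two rules} (R2). The composition vanishes in $A$, so it is a combination of the rules $v-\mathrm{nf}(v)$ with $v$ among its own words. These words are below $w$.

(ii) {\it A rule} (R3) {\it and a rule $f$ of type} (R2) {\it or} (R6). Then $w=\bar f\kappa$ or $w=g_i\bar f$. Using (R3) on words below $w$, the composition reduces to $\pm\kappa f$ or $\pm fg_i$ respectively. We have $\kappa\bar f<\bar f\kappa$ in the first case and $\bar fg_i<g_i\bar f$ in the second.

(iii) {\it Two rules $\phi(f),\phi(g)$}. They overlap in whole blocks, so $w=\phi(w')$ for a shorter ambiguity $w'$ of $f$ and $g$. By induction $w'$ is resolvable. Applying $\phi$ resolves $w$, since $\phi$ preserves the order and $\phi(\CR)\subset\CR$.
\end{proof}

\subsection{Proof of Theorem \ref{main0}}
Set $B=k\la Y\ra/(\CR)$. By \eqref{fixed} and Proposition \ref{higman}(b), we have $(\CR)=(\CG(\TM))$, and $B$ is finitely presented. By Lemmas \ref{diamond} and \ref{confluent}, the set $\mathcal B$ of irreducible words is a basis of $B$. It contains $1$ and the basis of $A$ used in (R2), so $A\subset B$.

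By (R6), $\phi$ descends to $B$. For $u\in\mathcal B$ put $a_u=ac^j$, where $w_j=\phi(u)$. Then (R5) is property (a), which implies that $\phi$ is injective. The space $\phi(B)$ is spanned by the irreducible words $\phi(u)$, $u\in\mathcal B$, so it does not contain the irreducible word $a$. These spanning words lie in $K^*$, so (b) follows from (R4) and (c) from (R3). \qed

\section{Proofs of Theorems \ref{main1} and \ref{main2}}

\subsection{Simple coefficient algebras}
We first turn the pair $(B,\phi)$ into a simple algebra.

\begin{prpt}\label{simple}
Every finitely generated associative algebra $A\ne0$ with solvable word problem embeds in a finitely presented central simple algebra $S$ with $S=[S,S]$.
\end{prpt}
\begin{proof}
Take $B$ and $\phi$ from Theorem \ref{main0}, and let $N$ be the direct limit of $B\xrightarrow{\phi}B\xrightarrow{\phi}\cdots$. Then $\phi$ extends to an automorphism of $N$, and $N$ is the increasing union of the subalgebras $B_j=\phi^{-j}(B)$. Let
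\[
S=\bigoplus_{m\in\Z}Nt^m,\qquad tx=\phi(x)t\quad(x\in N).
\]
This algebra is obtained from $B$ by adjoining an invertible element $t$ with $ty=\phi(y)t$ for each generator $y$. So it is finitely presented.

By Theorem \ref{main0}(a), $N$ is simple. Its center is $k$: after applying a power of $\phi$, a central element $x$ lies in $\phi(B)$, and then $x=xa_1b=a_1xb\in k$.

We claim that, for $x\in N$ and $m\ne0$,
\begin{equation}\label{outer}
yx=x\phi^m(y)\ \text{ for all }y\in N\quad\Longrightarrow\quad x=0.
\end{equation}
If $x\ne0$, then $Nx=xN$ is a non-zero ideal, so $x$ is invertible. Choose $j$ with $x^{\pm1}\in B_j$. Then $\phi^m(B_j)=x^{-1}B_jx=B_j$, which contradicts $\phi(B)\ne B$.

By \eqref{outer}, the center of $S$ lies in $N$, and so equals $k$. In a non-zero ideal of $S$, choose $f=\sum_{i=0}^mx_it^i$ with $x_0\ne0$ and $m$ minimal. As $N$ is simple, we may assume $x_0=1$. For $y\in N$, the element $yf-fy$ has no constant term, so it vanishes by minimality. Now \eqref{outer} gives $f=1$. Thus $S$ is simple.

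Finally, Theorem \ref{main0}(b) gives $N=[N,z]$. Since $z$ commutes with $t$, we get $S=[S,z]$.
\end{proof}

The K\"unneth formula $\HH_*(R\ot R')\cong\HH_*(R)\ot\HH_*(R')$ (\cite[Section 4.2]{Lo}) and $\HH_0(S)=0$ give, for every associative algebra $P$,
\begin{equation}\label{kunneth}
\HH_0(P\ot S\ot S)=\HH_1(P\ot S\ot S)=0.
\end{equation}
Note also that finite presentability and central simplicity are both preserved by tensor products.

\subsection{Proof of Theorem \ref{main1}}
Necessity is Lemma \ref{easy}(a). Let $L$ be recursively presented. The same relations present $U(L)$, so $U(L)$ embeds in a finitely presented algebra $P$ by Corollary \ref{belyaev}. Take $S$ from Proposition \ref{simple} with $A=k$, and set $R=P\ot S\ot S$. By \eqref{kunneth} and Proposition \ref{glfp}(a), $\gl_5(R)$ is finitely presented. The map $x\mapsto xE_{11}$ embeds $L$ in it. \qed

\subsection{Proof of Theorem \ref{main2}}
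Necessity is Lemma \ref{easy}(b), and sufficiency for associative algebras is Proposition \ref{simple}.

Let $L$ be a Lie algebra with solvable word problem. List the Lie monomials in its generators, and keep those that are independent of their predecessors. This gives an ordered basis in which coordinates are computable. By the Poincar\'e--Birkhoff--Witt theorem, $U(L)$ has solvable word problem.

Take $S\supset U(L)$ from Proposition \ref{simple}, and set $R=S\ot S$. By \eqref{kunneth} and Proposition \ref{glfp}(b), $\gl_5(R)/k$ is finitely presented and central simple. Again $x\mapsto xE_{11}$ embeds $L$ in it. \qed

\section{Proof of Theorem \ref{main3}}

Necessity is classical (see \cite{BH}). For sufficiency we use the following result. The simple group in it is the twisted Brin--Thompson group of the action.

\begin{thm}[\cite{BZ,Za}]\label{typeA}
Let a finitely presented group act faithfully on a countable set, with finitely generated point stabilizers and finitely many orbits of two-element subsets. Then it embeds in a finitely presented simple group.
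\end{thm}

\subsection{Steinberg groups}
We write $[x,y]=xyx^{-1}y^{-1}$ and ${}^xy=xyx^{-1}$. For a ring $R$, the Steinberg group $\St_n(R)$ has generators $x_{ij}(r)$, where $1\le i\ne j\le n$ and $r\in R$. They are additive in $r$ and satisfy the group versions of (S1) and (S2). This group maps onto the elementary group $\El_n(R)$. If $R$ is a finitely presented ring and $n\ge4$, then $\St_n(R)$ is finitely presented (\cite{KM}).

\begin{lemt}\label{affine}
Let $R$ be a finitely presented ring, $J$ a finitely generated left ideal, and $n\ge4$. Then $(R/J)^n\rtimes\St_n(R)$ is finitely presented.
\end{lemt}
\begin{proof}
The subgroup $U_l=\la x_{ij}(r)\mid j\ne l\ra$ is finitely generated, because $x_{ij}(rs)=[x_{ip}(r),x_{pj}(s)]$ with $p\notin\{i,j,l\}$. So we obtain a finitely presented group $\Pi$ by adjoining to $\St_n(R)$ elements $v_1,\dots,v_n$ with
\[
[v_i,v_j]=1,\qquad [x_{ij}(1),v_j]=v_i,\qquad [U_l,v_l]=1.
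\]
Put $v_{ij}(r)=[x_{ij}(r),v_j]$. It commutes with $v_l$ for $l\ne j$, and with $x_{pq}(s)$ for $q\ne i,j$ and $p\ne j$. For distinct $i,j,l$ we have
\begin{equation}\label{conj}
{}^{x_{ij}(r)}v_{jl}(s)=[x_{il}(rs)x_{jl}(s),v_l]={}^{x_{il}(rs)}v_{jl}(s)\cdot v_{il}(rs).
\end{equation}
For $s=1$ this reads $v_{ij}(r)v_j=v_jv_{il}(r)$. Hence $v_{ij}(r)$ is independent of $j$, and we call it $v_i(r)$.

Choosing $j$ suitably, we see that $v_i(r)$ commutes with every $v_l$ and with every $x_{pq}(s)$, $q\ne i$. It therefore commutes with every $v_p(s)$. Expanding $[x_{ij}(r)x_{ij}(s),v_j]$ gives $v_i(r+s)=v_i(r)v_i(s)$, and \eqref{conj} becomes ${}^{x_{ij}(r)}v_j(s)=v_j(s)v_i(rs)$. So the natural map $\Pi\to R^n\rtimes\St_n(R)$ is an isomorphism. Finally, $J^n$ is the normal closure of the $v_i(f)$, with $f$ running over generators of $J$.
\end{proof}

\subsection{Removing the central extension}
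Let $G$ be a finitely generated group with solvable word problem, and take $k=\mathbb F_2$. Let $\CL$ be the Leavitt algebra, with generators $s_1,s_2,s_1^*,s_2^*$ and relations
\[
s_i^*s_j=\delta_{ij},\qquad s_1s_1^*+s_2s_2^*=1.
\]
By the diamond lemma, the words avoiding all $s_i^*s_j$ and $s_2s_2^*$ form a basis of $\CL$. So $A=kG\ot\CL$ is non-zero and has solvable word problem. Take $B$ and $\phi$ from Theorem \ref{main0}.

Set $R=B\ot B^{\mathrm{op}}$, a finitely presented ring, and view $A$ inside $B\ot1$. We also write $\phi$ for the endomorphism $\phi\ot\phi$ of $R$. Then $\phi(R)$ commutes with $\CL$. The left $R$-module $B$ is $R/J$, where $J$ is generated by the elements $y\ot1-1\ot y$ for the generators $y$ of $B$. Theorem \ref{main0}(a) gives
\begin{equation}\label{large}
R\cdot\phi(x)=B\quad(0\ne x\in B),\qquad \phi(r)\cdot B\ne0\quad(0\ne r\in R).
\end{equation}
For the second statement, note that $a_u\big(\phi(r)\cdot(ba_v)\big)b$ is the coefficient of $u\ot v$ in $r$.

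\begin{lemt}\label{ktwo}
(a) The homomorphism $\St_4(R)\to\St_8(R)$, $x_{ij}(r)\mapsto x_{ij}(\phi(r))$, factors through $\El_4(R)$.

(b) The group $G$ embeds in $\El_4(R)$.
\end{lemt}
\begin{proof}
Let $(u,u^*)$ be one of $(1,1)$, $(s_1,s_1^*)$, $(s_2,s_2^*)$, and put $e=uu^*$. The three values of $e$ are $1,e_1,e_2$, where $e_1,e_2$ are orthogonal idempotents with sum $1$. The element $x_{12}(u)x_{21}(-u^*)x_{12}(u)$ has matrix
\[
W=\begin{pmatrix}1-e&u\\-u^*&0\end{pmatrix},\qquad\text{with}\qquad
W^{-1}=\begin{pmatrix}1-e&-u\\u^*&0\end{pmatrix}.
\]

(a) Define homomorphisms $\iota_e,\iota':\St_4(R)\to\St_8(R)$ by
\[
\iota_e(x_{ij}(r))=x_{ij}(e\phi(r)),\qquad \iota'(x_{ij}(r))=x_{i+4,j+4}(\phi(r)).
\]
The images of $\iota_{e_1}$ and $\iota_{e_2}$ commute. For generators with non-opposite indices this follows from $e_1e_2=e_2e_1=0$. For opposite indices, write one of them as a commutator through a third index. Hence $\iota_1(g)=\iota_{e_1}(g)\iota_{e_2}(g)$ for all $g$.

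We use a direct consequence of the Steinberg relations. Let $I$ be a set of indices and $l\notin I$. A word in the $x_{ij}$ with $i,j\in I$ acts by conjugation on the columns $\prod_{i\in I}x_{il}(r_i)$ through its matrix, and on the rows $\prod_{i\in I}x_{li}(r_i)$ through the inverse matrix. By the formulas for $W^{\pm1}$, the element
\[
w=\prod_{i=1}^4x_{i,i+4}(u)\,x_{i+4,i}(-u^*)\,x_{i,i+4}(u)
\]
therefore conjugates $x_{i+4,j+4}(r)$ to $x_{ij}(uru^*)$. Since $\phi(R)$ commutes with $\CL$, we get $\iota_e(g)={}^w\iota'(g)$.

Now let $g$ have trivial matrix. By the same fact, $\iota'(g)$ commutes with all $x_{i+4,l}(r)$ and $x_{l,i+4}(r)$ for $i,l\le4$. These generate $\St_8(R)$, so $\iota'(g)$ is central. Thus $\iota_e(g)=\iota'(g)$ for all three values of $e$. It follows that $\iota_1(g)=\iota_1(g)^2$, and so $\iota_1(g)=1$.

(b) For $g\in G$ put $g_e=ge+1-e$. As $G$ commutes with $\CL$, we have
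\[
W\diag(1,g)W^{-1}=\diag(g_e,1),\qquad g=g_{e_1}g_{e_2}.
\]
The invertible diagonal matrices normalize $\El_2(R)$. So the three matrices $\diag(g_e,1)$ have the same class modulo $\El_2(R)$, and this class equals its own square. Hence $\diag(g,1)\in\El_2(R)$.
\end{proof}

\subsection{A doubly transitive action}
Let $Q$ be the $4\times8$ block diagonal matrix with four blocks $(s_1\ s_2)$. It is invertible, and conjugation by $Q$ carries $\El_8(R)=\El_4(M_2(R))$ onto $\El_4(R)$. On the group $P=B^4\rtimes\El_4(R)$ define an injective endomorphism $\psi$ by
\[
\psi(v)=Q\begin{pmatrix}\phi(v)\\0\end{pmatrix},\qquad
\psi(g)=Q\begin{pmatrix}\phi(g)&0\\0&1\end{pmatrix}Q^{-1}
\qquad(v\in B^4,\ g\in\El_4(R)).
\]
Let $\Gamma=\la P,t\mid txt^{-1}=\psi(x),\ x\in P\ra$ be the ascending HNN extension.

\begin{lemt}\label{gammafp}
The group $\Gamma$ is finitely presented.
\end{lemt}
\begin{proof}
By Lemma \ref{ktwo}(a), $\psi$ factors as $P\xrightarrow{\sigma}\tilde P\xrightarrow{\rho}P$, where $\tilde P=B^8\rtimes\St_8(R)$. The direct limits of $(P,\rho\sigma)$ and $(\tilde P,\sigma\rho)$ are isomorphic, compatibly with their shift automorphisms. Taking semidirect products with $\Z$ gives
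\[
\Gamma\cong\la\tilde P,t\mid txt^{-1}=\sigma\rho(x),\ x\in\tilde P\ra.
\]
By Lemma \ref{affine}, $\tilde P$ is finitely presented, and the displayed relations need only be imposed on its generators.
\end{proof}

We can now prove Theorem \ref{main3}. Set
\[
V=\bigcup_{j\ge0}t^{-j}B^4t^j,\qquad \Gamma_1=\bigcup_{j\ge0}t^{-j}\El_4(R)t^j,\qquad \Gamma_0=\Gamma_1\rtimes\la t\ra.
\]
Then $\Gamma=V\rtimes\Gamma_0$ acts on the countable set $V$, with $V$ acting by translations and $\Gamma_0$ by conjugation. The stabilizer of $0$ is $\Gamma_0=\la\El_4(R),t\ra$, which is finitely generated.

Let $0\ne v\in B^4$. By \eqref{large}, one of the first four coordinates of $(\phi(v),0)\in B^8$ generates the $R$-module $B$. Elementary operations therefore carry this vector to $(0,\dots,0,1)$. So all the vectors $\psi(v)$ with $v\ne 0$ lie in one $\El_4(R)$-orbit. Hence $\Gamma_0$ is transitive on $V\setminus\{0\}$, and $\Gamma$ is doubly transitive on $V$.

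Let $D\subset\Gamma_0$ be the kernel of the action. A non-trivial element of $\Gamma_1$ is conjugate to some $\psi(g)$ with $1\ne g\in\El_4(R)$, and $\psi(g)$ acts non-trivially on $B^4$ by \eqref{large}. So $D\cap\Gamma_1=1$, and $D$ is cyclic. By Lemma \ref{gammafp}, $\Gamma/D$ is finitely presented, and by Lemma \ref{ktwo}(b) it contains $G$. Its action on $V$ satisfies the hypotheses of Theorem \ref{typeA}. Therefore $G$ embeds in a finitely presented simple group. \qed

\end{document}
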